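\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Ga}{\mathbb G_a}
\renewcommand{\P}{\mathbb P}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title[A non-unirational threefold]{A rationally connected threefold that is not unirational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the rational curves on the pull-back of a general affine cubic threefold by the Lang isogeny in characteristic $2$. Two general points lie on a rational curve, and three do not. Consequently, there is a smooth projective rationally connected threefold that is not unirational.
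\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a variety over an algebraically closed field $k$. It is \emph{unirational} if there is a dominant rational map from a projective space to $X$. It is \emph{rationally connected} if, over an uncountable algebraically closed extension of $k$, two general points of $X$ lie on a rational curve. (Rational curves are always irreducible in this paper. See \cite[Chapter IV]{Kollar} for these notions.) Unirational varieties are rationally connected. The converse has been a basic question since rational connectedness was introduced in \cite{Campana, KMM}; see \cite{Kollar01}. It holds for curves, and for surfaces in characteristic $0$, so that threefolds are the classical test case.

In positive characteristic, both classes contain varieties of non-negative Kodaira dimension. For example, Shioda \cite{Shioda74} parametrized the Fermat surface of degree $p+1$ in characteristic $p$, and Zou \cite{Zou} proved that supersingular $K3$ surfaces of Artin invariant at most $9$ are unirational. These parametrizations are inseparable. A proof of non-unirationality has to exclude such maps, which pull pluricanonical forms back to zero.

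In this paper, we answer the question negatively for threefolds in characteristic $2$. Let $k$ be of characteristic $2$, let $f\in k[x_1,\dots,x_4]$ be a polynomial of degree $3$, and let $Y\subset \A^4$ be the hypersurface $f=0$. For a power $q$ of $2$, the Lang isogeny
$$
\pi:\A^4\to\A^4,\qquad (z_1,\dots,z_4)\mapsto (z_1^q+z_1,\dots,z_4^q+z_4)
$$
is an \'etale Galois covering with group $\F_q^4$. We put
$$
X:=\pi^{-1}(Y)=\{\,f(z_1^q+z_1,\dots,z_4^q+z_4)=0\,\}.
$$
We assume that $f$ is general. The conditions that we need are listed in Definition~\ref{def:adm}.

\begin{theorem}\label{thm:main}
Suppose that $q\ge 2^9$. Then $X$ is a smooth irreducible threefold with the following properties.
\begin{itemize}
\item[(1)] $X$ is rationally connected.
\item[(2)] The triples of points of $X$ that lie on a rational curve are contained in a proper closed subset of $X\times X\times X$.
\end{itemize}
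\end{theorem}

Any three points of an affine space lie on a rational curve. Hence (2) implies that $X$ is not unirational, and then neither is $X\times\P^m$. By \cite{CP}, the threefold $X$ has a smooth projective model. Thus we obtain:

\begin{corollary}\label{cor:main}
Over every algebraically closed field of characteristic $2$, and in every dimension $\ge 3$, there is a smooth projective rationally connected variety that is not unirational. \qed
\end{corollary}

To our knowledge, no such threefold was known in any characteristic. Our example is not separably rationally connected, and we make no claim about characteristic $0$.

Assertion (2) is deduced from a description of where the rational curves lie.

\begin{theorem}\label{thm:curves}
Suppose that $q\ge 2^9$. There are finitely many algebraic families of surfaces in $Y$, each with at most two parameters, such that $\pi$ maps every rational curve on $X$ into a member of one of these families.
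\end{theorem}

The main family is indexed by the Fano surface $S$ of lines on the cubic threefold. In characteristic $2$, a parabola is a translate of a subgroup of $\Ga^4$, so that its inverse image under $\pi$ consists of rational curves. The parabolas on $Y$ that are coplanar with a given line $\ell$ sweep out a surface $\Sigma_\ell$, and $\pi^{-1}(\Sigma_\ell)$ is unirational for general $\ell$. Two parameters are enough to make such a surface pass through two general points. Conversely, we show that the image in $Y$ of the generic point of any rational curve on $X$ lies on a distinguished translate of a subgroup, and that this translate determines a line. We thus get a map from $\P^1$ to $S$, which has to be constant.

The use of jets to produce a translate of a subgroup goes back to the theorem of Bloch and Ochiai \cite{Ochiai}, and appears over function fields in \cite{AV, Buium}. In the presence of Frobenius, sums of subvarieties cause exceptions to statements of this kind, as in \cite{MS}. Church \cite{Church} restricted the rational curves on certain supersingular product-quotient surfaces by means of symmetric differentials; his method excludes uniruledness, whereas we must allow a large supply of rational curves. The parametrization of a pencil of additive curves after an inseparable base change is a device of Shioda \cite{Shioda77}. The facts that we use about $S$ are due to Clemens and Griffiths \cite{CG} and to Altman and Kleiman \cite{AK}.

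The paper is arranged in the following way. In \S\ref{sec:prelim}, we fix the conditions on $f$ and collect facts about lines and about subgroups of $\Ga^4$. In \S\ref{sec:cubic}, we show that $Y$ contains no surface that is a sum of two curves, and we classify the translates of one-dimensional subgroups on $Y$. Theorem~\ref{thm:curves} and Theorem~\ref{thm:main}\,(2) are proved in \S\ref{sec:curves}. The irreducibility of $X$ and Theorem~\ref{thm:main}\,(1) are proved in \S\ref{sec:RC}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cubic forms in characteristic $2$}

From now on, $k$ is algebraically closed of characteristic $2$. We put $V:=k^4$, and write $f=f_3+f_2+f_1+f_0$ with $f_i$ homogeneous of degree $i$. We regard $\P(V)$ as the hyperplane at infinity of $\P^4$, and use the same letter for a non-zero vector and for its point in $\P(V)$. Let $\Yb\subset\P^4$ be the closure of $Y$, and let $D\subset\P(V)$ be the cubic surface $f_3=0$.

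Let $P(v;a)$ be the derivative of $f_3$ at $v$ in the direction $a$. It is quadratic in $v$ and linear in $a$, and we have
\begin{equation}\label{eq:polar}
f_3(v+a)=f_3(v)+P(v;a)+P(a;v)+f_3(a),\qquad P(v;v)=f_3(v).
\end{equation}
For a smooth point $a\in D$, the tangent plane of $D$ at $a$ is $\P(V_a)$, where
$$
V_a:=\{\,b\in V\mid P(a;b)=0\,\}.
$$
The polarization
$$
\Psi(v,v',a):=P(v+v';a)-P(v;a)-P(v';a)
$$
is the coefficient of $t_1t_2t_3$ in $f_3(t_1v+t_2v'+t_3a)$. Since the characteristic is $2$, it is an \emph{alternating} trilinear form on $V$.

Suppose that $\Psi\ne0$. Then its kernel is spanned by a vector $n$. The form $\Psi$ vanishes on a three-dimensional subspace if and only if that subspace contains $n$. A quadratic form with zero polarization is a square, and hence $P(\,\cdot\,;n)=\lambda^2$ for a linear form $\lambda$.

\begin{definition}\label{def:adm}
We call $f$ \emph{admissible} if the following hold.
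\begin{itemize}
\item[(A1)] $\Yb$ and $D$ are smooth.
\item[(A2)] $\Psi\ne0$, $f_3(n)\ne0$, and the plane cubic $\Gamma:=D\cap\{\lambda=0\}$ is smooth.
\item[(A3)] No plane section of $D$ has a point of multiplicity $3$.
\item[(A4)] For each line $\P(E)\subset D$, the form $f_2|_E$ is not equal to $P(\,\cdot\,;a)|_E$ for any $a\in V$.
\end{itemize}
\end{definition}

\begin{lemma}
A general cubic polynomial is admissible.
\end{lemma}

\begin{proof}
The conditions (A1) and (A2) are open. They hold for $g(x_1,x_2,x_3)+x_4^3+1$, where $g=x_1^3+x_1x_2x_3+x_2^2x_3+x_3^3$. The pairs of a plane in $\P(V)$ and a point on it form a variety of dimension $5$, and a triple point imposes $6$ linear conditions on $f_3$. This gives (A3). If $\P(E)\subset D$, then $P(\,\cdot\,;a)|_E=0$ for $a\in E$. Hence the forms in (A4) fill a space of dimension at most $2$ among the quadratic forms on $E$. Since $D$ has only $27$ lines, (A4) holds for general $f_2$.
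\end{proof}

\emph{We assume throughout that $f$ is admissible.} This property is preserved by translations of the coordinates, which add a form $P(\,\cdot\,;e)$ to $f_2$. It is also preserved by extensions of $k$. Thus the results of \S\S\ref{sec:prelim} and \ref{sec:cubic} are valid over every algebraically closed field containing $k$.

\begin{lemma}\label{lem:polar}
Let $E\subset V$ be a subspace of dimension $d$.
\begin{itemize}
\item[(1)] The linear map $a\mapsto P(\,\cdot\,;a)|_E$ on $V$ has rank at least $d$.
\item[(2)] If $d=3$, then the restriction of this map to $E$ has rank at least $2$, and $f_3|_E$ is non-zero and square-free.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:polar}, a common zero of all the forms $P(\,\cdot\,;a)$ would be a singular point of $D$. Fewer than $d$ forms have a common zero on $\P(E)$. This proves (1), and the first part of (2) follows. If $f_3|_E$ were zero or had a multiple factor, the forms with $a\in E$ would vanish along a curve in $\P(E)$. One further form would have a zero on that curve, which is impossible.
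\end{proof}

\subsection{Lines on the cubic threefold}

By the Lefschetz theorem \cite[Chapter IV, \S3]{Hartshorne}, every surface in $\Yb$ is cut out by a hypersurface. In particular, $\Yb$ contains no plane, and its hyperplane sections are reduced and irreducible. The scheme $S$ of lines on $\Yb$ is a smooth irreducible projective surface \cite{AK}.

\begin{lemma}\label{lem:lines}
{\rm (1)} Only finitely many lines on $\Yb$ pass through a given point of $D$.

{\rm (2)} If $N\subset\P^4$ is closed of dimension $\le1$, then a general line on $\Yb$ is disjoint from $N$.
\end{lemma}

\begin{proof}
Suppose that infinitely many lines pass through $b\in\Yb$. They lie in the tangent hyperplane section at $b$. This section is therefore a cone with vertex $b$, and the lines form a one-dimensional family. If $b\in D$, then the intersection of this cone with $\P(V)$ contradicts (A3). This proves (1). The set of such points $b$ is closed and disjoint from $\P(V)$, and hence it is finite. Therefore the lines that meet $N$ form a family of dimension $\le1$.
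\end{proof}

\begin{proposition}\label{prop:S}
The surface $S$ contains no rational curve.
\end{proposition}

\begin{proof}
We lift $\Yb$ to a smooth cubic over the ring of Witt vectors of $k$. The relative scheme of lines $\mathcal S$ is smooth and projective \cite{AK}. Let $H$ be its Pl\"ucker class. In characteristic $0$, the Albanese variety $J$ of the Fano surface carries a line bundle $\Theta$ whose pull-back by the Albanese map $\alpha$ is numerically equivalent to $\frac23H$ (\cite[\S\S10, 11]{CG}; see also \cite[Chapter 5]{Huybrechts}). After a finite extension of the base, $J$, $\alpha$ and $\Theta$ are defined over the fraction field.

By smooth proper base change and the N\'eron--Ogg--Shafarevich criterion, $J$ extends to an abelian scheme $\mathcal J$. By the N\'eron mapping property, $\alpha$ extends to a morphism $\mathcal S\to\mathcal J$ (see \cite[\S\S1.2, 7.4]{BLR}). Since $\mathcal J$ is regular, $\Theta$ extends as well. The class $M:=3\alpha^*\Theta-2H$ satisfies $M\cdot H=M^2=0$ on the generic fiber, and hence on $S$. By the Hodge index theorem, it is numerically trivial on $S$. A rational curve on $S$ would be contracted by $\alpha$, and so would have degree $0$ with respect to the ample class $H$.
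\end{proof}

\subsection{Additive curves}\label{subsec:additive}

An \emph{additive curve} is a translate of a reduced connected closed subgroup of $V=\Ga^4$ of dimension $1$. Over a perfect field, such a subgroup is isomorphic to $\Ga$, and all torsors under it are trivial \cite[Chapter 14]{Springer}. Thus an additive curve over $k$ is the image of a closed immersion
\begin{equation}\label{eq:additive}
t\mapsto e+v_0t+v_1t^2+\dots+v_mt^{2^m}\qquad(v_m\ne0),
\end{equation}
and its degree is $2^m$. An additive curve of degree $2$ is a \emph{parabola}, that is, a smooth conic with only one point at infinity.

\begin{lemma}\label{lem:coset}
Let $C$ and $Z$ be irreducible closed curves in $V$ with $\dim(C+Z)=1$. Then they are additive curves, and are translates of each other.
\end{lemma}

\begin{proof}
For every $z\in Z$, the curve $C+z$ is the closure of $C+Z$. Hence a translate of $Z$ lies in the identity component $G$ of the stabilizer of $C$. It follows that $\dim G=1$, and that $C$ and $Z$ are $G$-orbits.
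\end{proof}

\section{Curves on the cubic threefold}\label{sec:cubic}

\subsection{Sums of two curves}

The aim of this sub-section is the following:

\begin{proposition}\label{prop:sum}
Let $C$ and $Z$ be irreducible closed curves in $V$ such that $C+Z\subset Y$. Then they are additive curves, and are translates of each other.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:coset}, it suffices to derive a contradiction from $\dim(C+Z)=2$. After translations, $C$ and $Z$ contain $0$, and so both lie on $Y$. Let $A$ and $B$ be their linear spans. Since $Y$ contains no plane, we have $\dim(A+B)\ge3$.

Let $I(C)$ be the space of polynomials of degree $\le2$ on $A$ that vanish on $C$. Taking the quadratic part maps $I(C)$ isomorphically onto a space $\bar I(C)$ of quadratic forms on $A$. For $z\in Z$, the polynomial $f(\,\cdot+z)-f$ vanishes on $C$, has degree $\le2$, and has quadratic part $P(\,\cdot\,;z)$. By linearity,
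\begin{equation}\label{eq:IC}
P(\,\cdot\,;b)|_A\in\bar I(C)\qquad\text{for all } b\in B.
\end{equation}
A point at infinity of $C$ lies on $D$, and is a zero of every form in $\bar I(C)$. Hence
\begin{equation}\label{eq:tangent}
B\subset V_a\qquad\text{for every point $a$ at infinity of $C$.}
\end{equation}
The same statements hold with the roles of $C$ and $Z$ exchanged. In particular, $\dim A\le 3$ and $\dim B\le3$.

\smallskip\noindent
{\bf Step 1.} \emph{Neither curve is a line or a conic.}
If $C$ were a line, the lines $C+z$ would contradict Lemma~\ref{lem:lines}\,(1). Suppose that $C$ is a conic $\{g=0\}\subset A$. There are infinitely many planes $z+A$ with $z\in Z$, and $g$ divides $f(\,\cdot+z)|_A$.

If $\P(A)\not\subset D$, the quotient has degree $1$, and its linear part does not depend on $z$. We get infinitely many parallel lines on $Y$, again contradicting Lemma~\ref{lem:lines}\,(1).

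If $\P(A)\subset D$, then $f|_A$ is a scalar multiple of $g$, so that $f_2|_A$ lies in the one-dimensional space $\bar I(C)$. Take $b\in B\setminus A$. The map in Lemma~\ref{lem:polar}\,(1) for $E=A$ kills $A$, and hence $P(\,\cdot\,;b)|_A\ne0$. By \eqref{eq:IC}, this form spans $\bar I(C)$. This contradicts (A4).

\smallskip\noindent
{\bf Step 2.} \emph{We have $\dim A=\dim B=3$.}
Otherwise we may assume that $C$ is a plane cubic. Then $\bar I(C)=0$, and \eqref{eq:IC} and Lemma~\ref{lem:polar}\,(1) give $\dim B\le2$. Thus $Z$ is a plane cubic as well. From \eqref{eq:polar} and \eqref{eq:IC} for both curves, we obtain
$$
f_3(a+b)=f_3(a)+f_3(b)\qquad(a\in A,\ b\in B).
$$
If $A\cap B=0$, then $\Psi=0$, contrary to (A2). If $A\cap B$ is spanned by $v\ne0$, then $f_3(v)=P(v;v)=0$, and $f_3|_{A+B}$ is invariant under the translations by $kv$. This contradicts (A3).

\smallskip\noindent
{\bf Step 3.} \emph{We have $A=B$.}
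Suppose not, and put $E:=A\cap B$. Let $a$ and $a'$ be any points at infinity of $C$ and $Z$. By \eqref{eq:tangent}, we have $V_a=B$ and $V_{a'}=A$. Hence $a$ and $a'$ are distinct points of the line $\P(E)$, and this line is tangent to $D$ at both of them. Therefore $\P(E)\subset D$.

Let $\xi$ be a linear form on $A$ with kernel $E$. For $v\in E$, the form $P(\,\cdot\,;v)$ vanishes on $E$, and so $P(\,\cdot\,;v)|_A=\xi\, l_v$ with $l_v$ linear. Suppose that $\Psi|_A\ne0$. Then the polarization $\xi\wedge l_v$ of this form is non-zero for $v\ne0$. Thus \eqref{eq:IC} yields a basis $\xi,l_1,l_2$ of $A^*$ such that $\xi l_1$ and $\xi l_2$ agree on $C$ with polynomials of degree $\le1$. Choose a place of $C$ at which $\xi$ has a pole. Its center lies on $\P(E)$, and hence the largest pole order among $\xi,l_1,l_2$ is attained by some $l_i$. But $\xi l_i$ has a pole of still larger order, which is absurd.

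Hence $\Psi|_A=0$, that is, $n\in A$. In the same way, $n\in B$. Then $n\in \P(E)\subset D$, contrary to (A2).

\smallskip\noindent
{\bf Step 4.} \emph{The case $A=B$ does not occur.}
Here the closure of $C+Z$ is the irreducible cubic surface $Y\cap A$.

Suppose first that $\Psi|_A=0$. The forms in \eqref{eq:IC} are then squares. By Lemma~\ref{lem:polar}\,(2), the curve $C$ lies on two quadrics $l_i^2+m_i=0$ $(i=1,2)$, where $l_i$ and $m_i$ are linear forms and $l_1,l_2$ are independent. These equations define a one-dimensional subgroup of $A$, and hence $C$ is a subgroup. The same holds for $Z$, and so for $Y\cap A$. For $b\in Y\cap A$, the polynomial $f(\,\cdot+b)-f$ therefore vanishes on $Y\cap A$. Having degree $\le2$, it vanishes on $A$. Thus $P(\,\cdot\,;b)|_A=0$ for all $b\in A$, contradicting Lemma~\ref{lem:polar}\,(2).

Suppose next that $\Psi|_A\ne0$. The three partial derivatives of $g:=f_3|_A$ have independent polarizations. By \eqref{eq:IC}, the curve $C$ lies on three independent quadrics. Hence its closure is a twisted cubic, and these derivatives span $\bar I(C)$. They cut out the scheme at infinity of the twisted cubic, which has length $3$. If $(1:0:0)$ is a singular point of $g$ in coordinates $y_1,y_2,y_3$, then $g=y_1g_2(y_2,y_3)+g_3(y_2,y_3)$, and $g_2$ contains the monomial $y_2y_3$ because $\Psi|_A\neq 0$. So the point is a node, and the scheme above is reduced there. Consequently, $g$ has three nodes.

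We may thus assume that $g=y_1y_2y_3$ with respect to a basis $e_1,e_2,e_3$ of $A$. The closure of $C$ meets $\P(A)$ transversally at each $e_i$. At this point, $y_i$ has a simple pole on $C$, and the other two coordinates are regular. The only term of $f|_A$ that can have a double pole there is $f_2(e_i)y_i^2$. Since $f$ vanishes on $C$, we get $f_2(e_i)=0$. On the span $E$ of $e_1$ and $e_2$, the form $f_2$ is therefore a multiple of $y_1y_2=P(\,\cdot\,;e_3)|_E$. This contradicts (A4).
\end{proof}

\subsection{The additive curves on $Y$}

We attach to every additive curve $R\subset Y$ a line $\ell(R)\in S$. If $R$ is a line, then $\ell(R)$ is its closure. If $R$ is a parabola, then $\ell(R)$ is the line residual to $R$ in the plane section of $\Yb$ that contains $R$. The remaining curves are covered by the next proposition.

\begin{proposition}\label{prop:additive}
Let $R\subset Y$ be an additive curve that is neither a line nor a parabola. Then $R$ spans an affine hyperplane $H$, and is a quartic curve cut out in $H$ by two quadrics. The direction of $H$ is $V_b$ for a unique point $b=b(R)$ of $D$, and this point lies on $\Gamma$. Moreover, $R$ canonically determines an affine line $\ell(R)\subset Y\cap H$.
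\end{proposition}

\begin{proof}
We may assume that $e=0$ in \eqref{eq:additive}. Let $E$ be the span of the $v_i$. If $\dim E\le2$, then $2^m\le3$, because $Y$ contains no plane. Hence $\dim E\ge3$. For distinct $i,j,l$, the coefficient of $t^{2^i+2^j+2^l}$ in $f|_R$ is $\Psi(v_i,v_j,v_l)$. Thus $\Psi|_E=0$, so that $\dim E=3$ and $n\in E$.

Since $\Psi|_E=0$, we can write $f_3|_E=\sum_{i=1}^rl_i^2m_i$ with $l_i,m_i\in E^*$. We take $r$ minimal. Then the $l_i$ are linearly independent, and so are the $m_i$. By Lemma~\ref{lem:polar}\,(2), we have $r\ge2$.

Restriction to $R$ embeds $E^*$ into the space $\mathcal A:=\bigoplus_{i\ge0}k\,t^{2^i}$. Multiplication induces an injective linear map $\bigwedge^2\mathcal A\to k[t]/\mathcal A$. Hence $f|_R=0$ implies
$$
\textstyle\sum_i l_i^2\wedge m_i\in\bigwedge^2E^*.
$$
It follows that $\sum l_i^2\otimes m_i$ is zero in $(\mathcal A/E^*)\otimes E^*$, and so $l_i^2\in E^*$ for all $i$. A non-zero finite-dimensional subspace of $\mathcal A$ is not closed under squaring. Therefore $r=2$.

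The plane cubic $l_1^2m_1+l_2^2m_2=0$ has the unique singular point $b=\{l_1=l_2=0\}$. Thus $E=V_b$. From $n\in E$, we get $\lambda(b)^2=P(b;n)=0$, and so $b\in\Gamma$.

We have seen that $R$ lies on two quadrics $Q_1,Q_2$ in $E$ with quadratic parts $l_1^2,l_2^2$. Since $\deg R\ge4$, the closure of $R$ is the complete intersection of their closures. Hence $f|_E=M_1Q_1+M_2Q_2$ for unique polynomials $M_i$ of degree $\le1$, and the linear part of $M_i$ is $m_i$. The affine line $\ell(R):=\{M_1=M_2=0\}$ does not depend on the choice of a basis of the pencil of quadrics through $R$.
\end{proof}

In particular, every additive curve on $Y$ has degree $\le4$, and is cut out by polynomials of degree $\le2$.

\subsection{The surfaces $\Sigma_\ell$}\label{subsec:Sigma}

Let $\ell\in S$ be a line that does not lie on $D$. Write its affine part as $e+ka$, and put
$$
f(e+y)=f_3(y)+G(y)+L(y),\qquad\text{where}\quad G=f_2+P(\,\cdot\,;e)
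$$
and $L$ is linear. We have $f_3(a)=G(a)=L(a)=0$. For $v\in V$, we obtain
\begin{equation}\label{eq:residual}
f(e+ta+sv)=s\,\bigl(\alpha t^2+P(v;a)\,ts+\gamma s^2+\beta t+G(v)\,s+L(v)\bigr),
\end{equation}
where
\begin{equation}\label{eq:abc}
\alpha=P(a;v),\qquad \gamma=f_3(v),\qquad \beta=G(a+v)-G(v).
\end{equation}
The forms $\alpha$ and $\beta$ are linear in $v$. They and the quadratic form $P(\,\cdot\,;a)$ descend to $V/ka$. By Lemma~\ref{lem:polar}\,(1), we have $P(\,\cdot\,;a)\neq0$. We put
$$
\Sigma_\ell:=Y\cap\{\,x\mid P(x-e;a)=0\,\}.
$$
It contains the affine part of $\ell$. If the conic in \eqref{eq:residual} is a parabola, then $P(v;a)=0$, and so this parabola lies on $\Sigma_\ell$.

Suppose now that $\ell=\P(E)$ lies on $D$, and let $v_0,v_1$ be a basis of $E$. If $Y\cap(x+E)$ is a parabola, then the polarization of $(f_2+P(\,\cdot\,;x))|_E$ vanishes, that is,
$$
\Psi(v_0,v_1,x)+f_2(v_0+v_1)+f_2(v_0)+f_2(v_1)=0.
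$$
Since $n\notin E$, this is the equation of a hyperplane. We let $\Sigma_\ell$ be its intersection with $Y$. In both cases, $\Sigma_\ell$ is of pure dimension $2$, and we have shown:

\begin{lemma}\label{lem:Sigma}
If $R\subset Y$ is a line or a parabola, then $R\subset\Sigma_{\ell(R)}$. \qed
\end{lemma}

\section{Rational curves on $X$}\label{sec:curves}

In this section, $q\ge2^9$. We put $K:=k(u)$, and let $\Omega$ be an algebraic closure of $K$. A rational curve on $X$ has a birational parametrization $z=z(u)\in K^4$, and then $dz/du\ne0$. We put
$$
w:=(z_1^q,\dots,z_4^q),\qquad x:=z+w\in Y(K).
$$
Let $\zeta(\tau):=z(u+\tau)\in K[[\tau]]^4$ be the Taylor series of $z$, and consider the closed subset
$$
W:=\{\,y\in \Omega^4\mid f(\zeta(\tau)+y)\equiv0 \bmod \tau^q\,\}.
$$
It is defined by equations over $K$. Since $w(u+\tau)\equiv w(u)\bmod\tau^q$, we have $w\in W$.

\begin{lemma}\label{lem:height}
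The point $w$ is not isolated in $W$.
\end{lemma}

\begin{proof}
Write $z=(p_1,\dots,p_4)/p_0$ with polynomials $p_0,\dots,p_4$ having no common factor, and let $h\ge1$ be the maximum of their degrees. The polynomial $\Phi(u,y):=p_0(u)^3f(z(u)+y)$ has degree $\le3h$ in $u$ and degree $\le3$ in $y$. So do the coefficients $\Phi_j$ in
$$
\Phi(u+\tau,y)=\textstyle\sum_j\Phi_j(u,y)\,\tau^j .
$$
The set $W$ is defined by $\Phi_0,\dots,\Phi_{q-1}$. We regard these as sections of the ample class $\Lambda:=3hH_1+3H_2$ on $\P^1\times\P^4$, where $H_1$ and $H_2$ are the hyperplane classes of the factors.

Suppose that $w$ is isolated. Then the graph $\Delta$ of $w:\P^1\to\P^4$ is an irreducible component of the common zero locus of these sections. Starting with $W_0:=\P^1\times\P^4$, we can therefore choose, for $i=0,\dots,3$, a section $\Phi_j$ $(j<q)$ that does not vanish on $W_i$, and a component $W_{i+1}\supset\Delta$ of its zero locus on $W_i$. We have $W_4=\Delta$. Since $\Lambda$ and $H_2$ are nef, the number $W_i\cdot \Lambda^{4-i}\cdot H_2$ does not increase with $i$. Hence
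$$
qh=\Delta\cdot H_2\le \Lambda^4\cdot H_2=4\cdot3h\cdot3^3=324\,h,
$$
which contradicts $q\ge512$.
\end{proof}

We will use the following form of B\'ezout's theorem \cite[\S12.3]{Fulton}. If an ideal $I$ of $\Omega[c_1,\dots,c_4]$ is generated by polynomials of degree $\le3$, then the quotient ring has length at most $3^d$ at each minimal prime of $I$ of height $d$.

\begin{proposition}\label{prop:key}
There is exactly one irreducible closed curve $Z\subset W$ passing through $w$. The curve $R:=z+Z$ is an additive curve on $Y_\Omega$ that contains $x$ and is stable under $\Aut(\Omega/K)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:height}, there is at least one such curve $Z$. Let $I\subset\Omega[c_1,\dots,c_4]$ be the ideal generated by the cubics $f(c+y)$ with $y\in Z$, and let $\mathcal O$ be the local ring of $\A^4_\Omega$ at $z$. The substitution $c=\zeta(\tau)$ defines a homomorphism
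$$
\mathcal O/I\mathcal O\to\Omega[\tau]/(\tau^q),
$$
which is surjective because $dz/du\ne0$. Since $q>3^4$, the point $z$ is not isolated in the zero set $V(I)$ of $I$.

Every irreducible closed curve $C\subset V(I)$ satisfies $C+Z\subset Y_\Omega$. By Proposition~\ref{prop:sum}, we have $Z=w+G$ for a one-dimensional subgroup $G$, and every such $C$ is a translate of $G$. Hence $C:=z+G$ is an irreducible component of $V(I)$, and $R=x+G$ is an additive curve on $Y_\Omega$.

Let $I_C$ be the ideal of $C$. The length of $\Omega[c]/I$ at the generic point of $C$ is at most $27$. Thus $I_C^{27}\subset I$ holds at a general point of $C$. The translations by $G$ permute the generators of $I$ and act transitively on $C$. Hence this inclusion holds at $z$. For $\varphi\in I_C$, we get $\varphi(\zeta(\tau))^{27}\equiv0\bmod\tau^q$. Since $q>27\cdot8$, it follows that
$$
\varphi(\zeta(\tau))\equiv0\bmod\tau^9 .
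$$

Suppose that $Z'\ne Z$ is another curve as in the statement, and let $C'\neq C$ be the corresponding curve through $z$. The surjection $\mathcal O\to\Omega[\tau]/(\tau^9)$ kills both $I_C$ and $I_{C'}$, and so $C\cap C'$ has length at least $9$. On the other hand, $C$ and $C'$ are translates of additive curves on $Y_\Omega$. By Proposition~\ref{prop:additive}, we have $\deg C'\le4$, and some polynomial of degree $\le2$ vanishes on $C$ but not on $C'$. Hence the length is at most $8$. This contradiction proves the uniqueness. The last assertion follows from it, because $W$, $w$ and $z$ are stable under $\Aut(\Omega/K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
We take the following surfaces in $Y$:
\begin{itemize}
\item[(i)] the surfaces $\Sigma_\ell$ with $\ell\in S(k)$, and
\item[(ii)] the sections of $Y$ by the hyperplanes $e+V_b$ with $b\in\Gamma(k)$ and $e\in V$.
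\end{itemize}
Those in (i) form a family over an open subset of $S$, together with $27$ further surfaces. Those in (ii) are parametrized by a line bundle over the curve $\Gamma$.

Let $R$ be the curve given by Proposition~\ref{prop:key}. The point $\ell(R)\in S(\Omega)$ is fixed by $\Aut(\Omega/K)$, and hence is rational over $k(u^{1/2^N})$ for some $N$. It thus defines a morphism $\P^1\to S$, which is constant by Proposition~\ref{prop:S}. In other words, $\ell:=\ell(R)$ lies in $S(k)$. If $R$ is a line or a parabola, then $x\in\Sigma_\ell(K)$ by Lemma~\ref{lem:Sigma}.

Otherwise, the same argument shows that $b:=b(R)$ lies in $\Gamma(k)$, because $\Gamma$ has genus $1$. The hyperplane spanned by $R$ contains the affine line $\ell$ and has the direction $V_b$. It is therefore defined over $k$, and $x$ lies on a surface of type (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm (2)}]
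The triples of points of $Y$ that lie on one of the surfaces in Theorem~\ref{thm:curves} form a constructible set of dimension at most $2+3\cdot2=8$. Since $\pi$ is finite, its inverse image in $X^3$ has dimension at most $8$, while $\dim X^3=9$.
\end{proof}

\section{Unirational surfaces on $X$}\label{sec:RC}

We regard the non-zero elements $c$ of $\F_q^4$ as linear forms on $V$. For each of them, we put
$$
N_c:=\{\,e'\in V\mid f_2+P(\,\cdot\,;e')\ \text{vanishes on}\ \ker c\,\}.
$$
By Lemma~\ref{lem:polar}\,(1), this set is empty, a point or a line. Let $S^\circ\subset S$ be the set of lines that are disjoint from the closures of all the $N_c$, from the lines on $D$, and from the sections of $D$ by the planes
$$
\lambda=0,\qquad P(n;\,\cdot\,)=0,\qquad c=0\quad(c\in\F_q^4\setminus\{0\}).
$$
By Lemma~\ref{lem:lines}\,(2), it is a dense open subset of $S$.

\begin{proposition}\label{prop:unirational}
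For $\ell\in S^\circ$, the surface $\pi^{-1}(\Sigma_\ell)$ is irreducible and unirational. Distinct lines in $S^\circ$ give distinct surfaces $\Sigma_\ell$.
\end{proposition}

\begin{proof}
We use the notation of \S\ref{subsec:Sigma}. The polarization of $P(\,\cdot\,;a)$ on $V/ka$ has the radical spanned by $n$, and $P(n;a)\ne0$. Hence this form defines a smooth conic $Q\subset\P(V/ka)$, all of whose tangent lines pass through $n$. Let $M$ be the function field of $Q$, and let $v\in V\otimes M$ represent the generic point of $Q$ in a fixed complement of $ka$. From now on, $\alpha,\beta,\gamma\in M$ are the values \eqref{eq:abc} at this $v$, and $g:=G(v)$.

\smallskip\noindent
{\bf Step 1.} \emph{The element $\alpha\gamma$ is not a square in $M$.}
Since $P(a;n)=\lambda(a)^2\ne0$, the line $P(a;\,\cdot\,)=0$ meets $Q$ transversally. At an intersection point $v'$, we have $f_3(v')\ne0$; otherwise the line through $a$ and $v'$ would lie on $D$ by \eqref{eq:polar}. Thus $\alpha\gamma$ has odd order at this point.

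\smallskip\noindent
{\bf Step 2.} \emph{For every $c\in\F_q^4\setminus\{0\}$, we have $d_c:=c(a)\,g+c(v)\,\beta\ne0$.}
As a function of $v$, this expression is a quadratic form that descends to $V/ka$. If it vanishes on $Q$, then it equals $\mu P(\,\cdot\,;a)$ for some $\mu\in k$. Restricting to $\ker c$, we find that the point $e+(\mu/c(a))\,a$ of $\ell$ lies on $N_c$. This has been excluded.

\smallskip\noindent
{\bf Step 3.} Let $R\subset Y_M$ be the conic
$$
\alpha t^2+\gamma s^2+\beta t+g s+L(v)=0
$$
in the plane $\{e+ta+sv\}$. \emph{Then $R$ is a parabola, and $\pi^{-1}(R)$ is geometrically connected.}

By Step 2, we have $(\beta,g)\ne(0,0)$. Hence $\delta:=\beta\sqrt\gamma+g\sqrt\alpha$ is non-zero by Step 1. The function $r:=\sqrt\alpha\,t+\sqrt\gamma\,s$ is then a coordinate on $R$ over the algebraic closure of $M$, with
$$
\delta t=g\,r+\sqrt\gamma\,(r^2+L(v)),\qquad \delta s=\beta\, r+\sqrt\alpha\,(r^2+L(v)).
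$$
In particular, $R$ is a parabola. The quotients of $\pi$ of degree $2$ are the coverings $\omega^2+\omega=c(x)$ with $c\in\F_q^4\setminus\{0\}$. It is enough to show that each of them is connected over $R$. On $R$, we have
$$
c(x)=\frac{\varepsilon_c}{\delta}\,r^2+\frac{d_c}{\delta}\,r+\text{const},\qquad\text{where}\quad \varepsilon_c:=c(a)\sqrt\gamma+c(v)\sqrt\alpha .
$$
Hence the covering splits only if
$$
d_c^2=\delta\,\varepsilon_c=c(a)\beta\gamma+c(v)g\alpha+d_c\sqrt{\alpha\gamma}.
$$
This is impossible by Steps 1 and 2.

\smallskip\noindent
{\bf Step 4.} The projection from $\ell$ maps $\Sigma_\ell\setminus\ell$ to $Q$. Its fibers have dimension $\le1$, because $Y$ contains no plane. Hence every irreducible component of $\pi^{-1}(\Sigma_\ell)$ dominates $Q$. The generic fiber of $\pi^{-1}(\Sigma_\ell\setminus\ell)\to Q$ is open in the smooth connected curve $\pi^{-1}(R)$. Therefore $\pi^{-1}(\Sigma_\ell)$ is irreducible, and so is $\Sigma_\ell$.

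We have $M=k(\theta)$ for some $\theta$. The curve $R$ is a torsor under the subgroup $\mathcal G\subset\Ga^4$ consisting of the vectors $ta+sv$ with $\alpha t^2+\gamma s^2+\beta t+gs=0$. Thus $\pi^{-1}(R)$ is a torsor under $\pi^{-1}(\mathcal G)$, which is smooth and connected by Step 3. By \S\ref{subsec:additive}, the curve $\pi^{-1}(R)$ becomes isomorphic to $\A^1$ over the perfect closure of $M$, and hence over $k(\theta^{1/2^N})$ for some $N$. This gives a dominant rational map from $\A^2$ to $\pi^{-1}(\Sigma_\ell)$.

Finally, the closure of the quadric $P(x-e;a)=0$ does not contain $D$. It therefore cuts out on $\Yb$ a multiple of the closure of $\Sigma_\ell$, and the multiplicity is determined by the degree. Hence $\Sigma_\ell$ determines this quadric. Since $Q$ is smooth, the singular locus of the quadric is $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The covering $X\to Y$ is finite and \'etale. Hence $X$ is smooth, and every connected component of $X$ meets $\pi^{-1}(\Sigma_\ell)$. By Proposition~\ref{prop:unirational}, $X$ is irreducible. It remains to prove (1). For this, we may assume that $k$ is uncountable.

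The surfaces $\Sigma_\ell$ with $\ell\in S^\circ$ are irreducible and pairwise distinct, so that their union is dense in $Y$. The incidence variety
$$
\{\,(\ell,x)\in S^\circ\times Y\mid x\in\Sigma_\ell\,\}
$$
is of pure dimension $4$. Hence a general point $x\in Y$ lies on infinitely many of these surfaces, and their union is again dense in $Y$. Thus the constructible set $\bigcup_{\ell\in S^\circ}\Sigma_\ell\times\Sigma_\ell$ is dense in $Y\times Y$.

It follows that two general points of $X$ lie on $\pi^{-1}(\Sigma_\ell)$ for some $\ell\in S^\circ$. By Proposition~\ref{prop:unirational}, the closure of this surface in a projective compactification of $X$ is the image of a smooth projective rational surface. Any two points of the latter lie on a rational curve \cite[IV.3.9]{Kollar}. Therefore $X$ is rationally connected.
\end{proof}

\begin{remark}
On a separably rationally connected variety, any finite number of general points lie on a rational curve \cite[IV.3.9]{Kollar}. By Theorem~\ref{thm:main}\,(2), no such variety dominates $X$, even inseparably.
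\end{remark}

\begin{remark}
Admissible polynomials exist over $\overline{\F}_2$. Hence the varieties in Corollary~\ref{cor:main} can be chosen to be defined over a finite field.
\end{remark}

\begin{remark}
The proof of rational connectedness rests on the fact that parabolas are additive curves, which fails in odd characteristic. Our construction therefore gives no example of dimension $3$ in odd characteristic. Nor does it decide whether every rationally connected surface is unirational.
\end{remark}

\end{document}
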